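\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\n}{\nabla}
\newcommand{\e}{\epsilon}
\newcommand{\ov}{\overline}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Div}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title[Noncollapsing without mean convexity]{Noncollapsing for Alexandrov immersed mean curvature flow without mean convexity}
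\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every closed Alexandrov immersed surface in $\R^3$ stays inner noncollapsed under mean curvature flow up to the first singular time: if the curvature is bounded at scale $r$ in a parabolic neighbourhood of a point, then the inscribed radius there is at least $\alpha r$. Previous results required either mean convexity (Lambert and M\"ader-Baumdicker) or embeddedness (Bamler and Kleiner). As an application, no blow-up limit which is convex with respect to the outward normal is collapsed.
\end{abstract}
\maketitle

\section{Introduction}

A noncollapsing estimate for mean curvature flow (MCF) prevents the enclosed region from becoming thin compared with the scale of the curvature. For mean convex embedded flows such estimates are due to White \cite{White}, Sheng and Wang \cite{ShengWang} and Andrews \cite{Andrews}, and the optimal constant was found by Brendle \cite{Brendle}. They underlie the regularity theory of Haslhofer and Kleiner \cite{HK} and the surgery of Brendle and Huisken \cite{BH}.

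Each of the two hypotheses has since been relaxed while keeping the other. Lambert and M\"ader-Baumdicker \cite{LM} proved noncollapsing for mean convex flows which are only Alexandrov immersed. Bamler and Kleiner \cite{BK} dispensed with mean convexity for embedded surfaces in $\R^3$ in their proof of the multiplicity one conjecture; see also \cite{Mult}. For arbitrary immersions collapsing does occur (see \cite{BLL}), and the singularities of such surfaces are studied by Ilmanen \cite{Ilmanen} and Buzano and Nguyen \cite{BuN}. Here we relax both hypotheses at once for surfaces. The relevant class was introduced by Alexandrov \cite{Alexandrov}.

\begin{defn}
An immersion $X:M^2\to\R^3$ of a closed surface is \emph{Alexandrov immersed} if it extends to an immersion $G:\ov\Omega\to\R^3$ of a compact $3$-manifold with $\partial\ov\Omega=M$.
\end{defn}

The inner estimate of \cite{LM} bounds the inscribed radius of $\ov\Omega$ from below by $\alpha/H$. When $H$ is allowed to vanish, $1/H$ has to be replaced, and we use the curvature scale as in Perelman's noncollapsing theorem \cite{Perelman}. Our main result is:
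\begin{center}
\emph{Every Alexandrov immersed MCF of closed surfaces in $\R^3$ is inner noncollapsed at the curvature scale, with no assumption on the mean curvature.}
\end{center}
This is Theorem \ref{thm:main}(a). We deduce it from an estimate which involves no curvature bound:
\begin{center}
\emph{In any parabolic ball of radius $r$, the inscribed radius is at least a fixed multiple of $r$ outside a set of small measure.}
\end{center}
The precise statement is Theorem \ref{thm:main}(b), which is a one-sided multiplicity one theorem for immersed flows. Finally, in Theorem \ref{thm:grim} and Corollary \ref{cor:convex} we obtain:
\begin{center}
\emph{The product of a grim reaper and a line, with $H>0$, is never a blow-up limit, and all convex blow-up limits with $H>0$ are noncollapsed.}
\end{center}

The outline of the proof is due to Bamler and Kleiner \cite{BK}. The distance between two sheets is a supersolution of the heat equation away from necks, necks have small capacity at almost self-similar scales, and only boundedly many scales are not almost self-similar. Their separation function is not available here, since sheets may cross as long as the inside of $\Omega$ does not lie between them. We therefore use a one-sided thickness, and must exclude that a thin part of $\Omega$ is created where other sheets cross or cancel. This is done by a perimeter comparison (Lemma \ref{lem:sweep}) and a study of the collapsed part of a limit flow (Proposition \ref{prop:limit}).

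We make no claim about outer noncollapsing, and we do not obtain the result in higher dimensions. There, even for embedded flows, Theorem \ref{thm:main}(b) would be a form of the multiplicity one conjecture, which to our knowledge is known only under further hypotheses, as in \cite{HanWang}. Our proof depends on dimension two through \eqref{eq:bounds} and the logarithmic cutoffs in Lemmas \ref{lem:barrier} and \ref{lem:tilt}.

\section{Notation}

Let $X:M\times[0,T)\to\R^3$, $T<\infty$, be a smooth solution of
\[\frac{dX}{dt}=-H\nu\]
with Alexandrov immersed initial data, where $\nu$ points out of $\ov\Omega$. We write $A$ for the second fundamental form, $\kappa_1\le\kappa_2$ for the principal curvatures and $\mu_t$ for the area measure. By \cite[Section 3]{LM} each $X(\cdot,t)$ extends to an immersion $G(\cdot,t)$ of $\ov\Omega$. These are constructed smoothly on successive time intervals, so after composing with diffeomorphisms of $\ov\Omega$ we may take $G$ to be smooth.

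We give $\ov\Omega$ the pulled back flat metric, write $\Omega$ for its interior and $d$ for the distance to $M$. A \emph{foot} of $z\in\Omega$ is a nearest point of $M$. A \emph{lift} of $K\subset\R^3$ is a continuous right inverse $K\to\Omega$ of $G(\cdot,t)$, and similarly in spacetime. Lifts of a connected set which agree at one point coincide, and the open ball of radius $d(z)$ about $G(z)$ lifts through $z$.

The \emph{inscribed radius} $R(x,t)$ is the radius of the largest round ball in $\ov\Omega$ touching $M$ at $x$. By \cite[Section 4.1]{LM}, which extends \cite{Brendle}, the function $\ov Z=1/R$ is continuous and satisfies
\begin{equation}\label{eq:Z}
\Box\ov Z\le|A|^2\ov Z-2\sum_{\kappa_j<\ov Z}\frac{(\n_j\ov Z)^2}{\ov Z-\kappa_j}\ ,\qquad \Box:=\frac d{dt}-\Delta\ ,
\end{equation}
in the viscosity sense. This does not require mean convexity. Almost every point of $\Omega$ lies at distance $l<R(x)$ along the inward normal from a unique foot $x$, and the volume element is
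\begin{equation}\label{eq:J}
J\,dl\,d\mu\ ,\qquad 0\le J=(1-l\kappa_1)(1-l\kappa_2)\le(1-lH/2)^2\ .
\end{equation}

Integrals over a ball $B\subset\R^3$ are taken over $X^{-1}(B)$, and $\iint$ refers to $d\mu_t\,dt$. By Huisken's monotonicity formula \cite{Huisken} and Ilmanen's integral curvature estimate \cite[(7) and Theorem 4]{Ilmanen}, there is a constant $C_0$ with
\begin{equation}\label{eq:bounds}
\int_{B_r}d\mu_t\le C_0r^2\ ,\qquad \int_{t_1}^{t_2}\!\!\int_{B_r}|A|^2\le C_0r^2\quad\text{if }t_2-t_1\le r^2\ ,
\end{equation}
for all balls $B_r$. Let $\cF$ be the class of closed Alexandrov immersed flows, on any time interval, which satisfy \eqref{eq:bounds}. It is invariant under translation and parabolic rescaling. All constants may depend on $C_0$.

For a function $\psi$ on spacetime, $\Box\psi=\partial_t\psi-\tr D^2\psi$, where the trace is over $\nu^\perp$. The kernel $\Gamma(q,t)=(4\pi t)^{-1}e^{-|q|^2/4t}$ satisfies $\Box\Gamma\ge0$ for $t>0$ and every $\nu$. We extend it by zero to $t\le0$. For $P=(p,t_P)$ put $\rho_P(Q)=\Gamma(P-Q)$ and
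\[\cQ(P,r)=B_r(p)\times(t_P-r^2,t_P+r^2)\ ,\qquad \cI(P,r)=\R^3\times[t_P-2r^2,t_P-r^2]\ .\]
If $v\ge0$, $\Box v\le g$ and $\phi\ge0$ is a function on spacetime, then
\begin{equation}\label{eq:weak}
\frac d{dt}\int v\phi\le\int g\phi+v\left[\partial_t\phi+\tr D^2\phi-2H\ip\nu{D\phi}-H^2\phi\right].
\end{equation}
For the weight $\phi=\omega:=e^{-\sqrt{1+|q|^2}}$ the bracket is at most $C\omega$. For $\phi=\rho_P$ it equals $-V_P^2\rho_P$, where $V_P=H-\frac{\ip{X-p}\nu}{2(t_P-t)}$. In particular $\Theta(P,r):=\int\rho_P\,d\mu_{t_P-r^2}$ is nondecreasing in $r$. It is bounded by \eqref{eq:bounds}, which we also use to control the tails of all weighted integrals.

\section{Preservation of slabs}

A \emph{slab} is an open half-space or the open region between two parallel planes. Its boundary planes are its \emph{walls}. We say that a sequence of Alexandrov immersions \emph{converges} to an open convex set $S$ if there are lifts of an exhaustion of $S$ by compact convex sets on which $d\to\dist(\cdot,\partial S)$ locally uniformly.

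\begin{lemma}\label{lem:static}
Let $G_i:\ov\Omega_i\to\R^3$ be Alexandrov immersions with the area bound in \eqref{eq:bounds} and with $\int_B|A|^2\to0$ for every ball $B$. Suppose that $G_i(z_i)\to p$ and that $d(z_i)$ has a finite positive limit. Then a subsequence converges to a slab $S\ni p$, with lifts through $z_i$.

Moreover, let $\Sigma$ be a disc in a wall and let $w_i$ converge to a unit vector transverse to $\Sigma$. Then all but a proportion $o(1)$ of the lines through $\Sigma$ parallel to $w_i$, lifted starting from $S$, first meet $M_i$ at a point where position and normal are within $o(1)$ of those of the wall.
\end{lemma}

\begin{proof}
\emph{Step 1: a convex limit.} Let $\underline d_i(q)$ be the minimum of $d$ on the lift of the segment $[p,q]$ which starts near $z_i$, or $0$ if there is no such lift. The $\underline d_i(q)$-neighbourhood of the segment lifts, so $\underline d_i$ is $1$-Lipschitz. Passing to a subsequence, $\underline d_i\to\underline d$, compact subsets of the starshaped set $S=\{\underline d>0\}$ lift, and on them $d\to d_\infty$.

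The function $d$ is locally semiconcave. Almost everywhere $D^2d$ has eigenvalues $0$ and $-\kappa_j/(1-d\kappa_j)$, so by \eqref{eq:J} its absolutely continuous part has local $L^1$ norm at most $C\int_B(|A|+|A|^2)\to0$. Hence $d_\infty$ is locally concave and $\underline d=\min\{d_\infty(p),d_\infty\}$ on $S$. Let $q_0,q_1\in S$ and $0\le\theta\le1$. As long as the triangle with vertices $p$ and $p+\theta(q_j-p)$ lies in $S$, we have $\underline d\ge\min_j\underline d(q_j)$ on it. By continuity in $\theta$, $S$ is convex. Since $d_\infty$ is $1$-Lipschitz and tends to zero at $\partial S$, while balls in $S$ lift, $d_\infty=\dist(\cdot,\partial S)$.

\emph{Step 2: the second claim holds if $S$ is a slab.} Fix a small $l$, and let $F_i$ be the set of feet of the points of $S$ which lie over $\Sigma$ at depth between $l$ and $2l$. These feet converge to $\Sigma$ and their normals converge to the normal of the wall. By \eqref{eq:J}, $l|\Sigma|\le l\mu(F_i)+o(1)$. Each $x\in F_i$ is touched by a ball centred at one of these points, so the line through $X(x)$ parallel to $w_i$, lifted from $S$, first meets $M_i$ at $x$. Projection along $w_i$ is therefore injective on $F_i$. Its Jacobian is $|\ip\nu{w_i}|$, and the claim follows.

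\emph{Step 3: $S$ is a slab.} Otherwise there are $y_0,y_1\in\partial S$ whose supporting planes are unique and not parallel. The open segment between them lies in $S$, and its direction $w$ is transverse to both planes. Choose a unit vector $n\perp w$ such that $y_0+n^\perp$ cuts these planes in two crossing lines. Let $B$ be an open ball containing $y_0$, $y_1$ and the crossing point.

Let $a_i\to0$ so slowly that $\int_B|A|=o(a_i^3)$ and that the magnifications by $1/a_i$ about $y_0$ and $y_1$ converge to half-spaces. Let $k_i(c)$ be the total curvature in $B$ of the curve $\{\ip Xn=c\}$. The coarea formula gives $\int k_i\,dc\le\int_B|A|$, and the tangent directions of this curve form a set of measure at most $2k_i(c)$. By Fubini's theorem there are unit vectors $w_i\perp n$ with $|w_i-w|\le a_i^2$ such that, for $c$ outside a set of measure $o(a_i)$, the curve is regular, has $k_i(c)\le a_i$ and is nowhere tangent to $w_i$ in $B$.

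By Step 2, one of these good sections contains a chord of $\ov\Omega_i$ parallel to $w_i$ whose endpoints converge to $y_0$ and $y_1$, with the corresponding normals. Slide this chord within the section towards the crossing point. As no boundary arc is tangent to $w_i$, it remains a chord of positive length with endpoints on the same two arcs. But these arcs converge in $C^1$ to crossing lines, a contradiction.
\end{proof}

\begin{proposition}\label{prop:slab}
Let $X^i\in\cF$ be defined on $[t_i,0]$, and suppose that for every ball $B$
\[\int_B|A|^2d\mu_{t_i}+\int_{t_i}^0\!\int_B|H|(1+|A|)\to0\ .\]
Suppose that $G_i(z_i,0)\to p$ and $d(z_i,0)\to l_0\in(0,\infty)$. Then a subsequence converges to a slab $S\ni p$, uniformly for $t\in[t_i,0]$, with spacetime lifts through $(z_i,0)$.
\end{proposition}

\begin{proof}
We first show that if a point $q$ in a bounded set has a lift with $d\ge l$ at time $t_i$, then this lift persists with $d\ge l-o(1)$. At a fixed point of $\R^3$ we have $\partial_td=-H(\text{foot})$ almost everywhere, and $J\le1$ where $H\ge0$. Let $a<l/4$. As long as $\ov B_a(q)$ lifts, \eqref{eq:J} shows that the volume integral of $\min\{d,l\}$ over it decreases at rate at most $l\int_{B_{2l}(q)}|H|$. Hence $d(q,t)\ge l-2a-o(1)>a$, so the ball continues to lift. Since $a$ is arbitrary, the claim follows.

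The part of a ball $B$ swept out by the flow has volume at most $\iint_B|H|\to0$. Simon's inequality \cite[(1.3)]{Simon} states that $1\le C(a^{-2}\int_{B_a}d\mu+\int_{B_a}H^2)$ for balls centred on the surface. With \eqref{eq:bounds}, it shows that for large $i$ the $a$-neighbourhood of $X^i(M_i,t_i)$ has volume at most $Ca$ in $B$. Thus some $p_i'\in B_{l_0/4}(p)$ is never swept and is at a definite distance from $X^i(M_i,t_i)$. Its lift near $z_i$ continues back to time $t_i$, where $d$ is bounded above by the first paragraph. Lemma \ref{lem:static} gives a slab $S$ at time $t_i$, and its lifts persist with $d\ge\dist(\cdot,\partial S)-o(1)$.

For the reverse inequality, consider the map sending $(x,t,w)$, with $w$ a unit tangent vector at $(x,t)$, to the line $X(x,t)+\R w$. Its Jacobian with respect to the invariant measure on lines is $|H||A(w,w)|$. So the lines which are tangent in $B$ at some time have measure $o(1)$. Let $y\in\partial S$ and let $a$ be small. By Lemma \ref{lem:static} there is a nearly normal segment in $B_{Ca}(y)$, from a point $q^-\in S$ at depth $a$ to an unswept point beyond the wall, which is never tangent to the surface and whose lift from $q^-$ meets $M_i$ at time $t_i$. The last property is then open and closed in time. Hence $d(q^-,t)\le Ca$ for all $t$, and it follows that $d\le\dist(\cdot,\partial S)+o(1)$.

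Finally, $d\ge l_0/2$ on the segment from the lift of $p_i'$ to $z_i$ at time $0$. So this segment stays in the lift of $S$.
\end{proof}

Consider a flow in $\cF$ on $[t_0,t_1]$ and parameters $\lambda,s\in(0,1)$, $L\ge10$. Put $H_s=(|H|-s^{-1/2})_+$.

\begin{defn}
A cylinder $\cC(p,t,r)=B_r(p)\times(t-L^2r^2,t)$ with $r\le s/\lambda$ is \emph{heavy} if
\[\iint_{\cC(p,t,r)}\left(|A|^2+L^4H_s^2\right)>\lambda^8L^2r^2\ .\]
A point $(x,t)$ is \emph{calm} if no cylinder $\cC(X(x,t),t,r)$ is heavy. The calm points form a closed set.
\end{defn}

\begin{cor}\label{cor:slab}
For every small $\delta>0$ there is $\lambda$ such that the following holds for all $L\ge10$ and $s\le s_0(\lambda,L)$. Let $(x,t)$ be calm, $t\ge t_0+s/2$ and $r\le s$. Suppose that $|G(z,t)-X(x,t)|\le2r$ and $r/2\le d(z,t)\le2r$. Then there is a slab $S$ such that, with
\[S'=\{q\in S\cap\ov B_{10r}(X(x,t)):\dist(q,\partial S)\ge\delta r\}\ ,\]
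the set $S'\times[t-r^2,t]$ has a lift through $(z,t)$ on which $|d-\dist(\cdot,\partial S)|\le\delta r/2$.
\end{cor}

\begin{proof}
Let $\varrho=r/\lambda$. For small $s_0$, the cylinder of radius $\varrho$ lies in the time interval of the flow, and on it $\iint(|A|^2+L^4H^2)\le3\lambda^8L^2\varrho^2$. So $\int_{B_\varrho}|A|^2\le6\lambda^8$ at some time in the cylinder before $t-\varrho^2$. By the Cauchy--Schwarz inequality, $\iint|H||A|\le3\lambda^6r^2$ and $\iint|H|\le C\lambda r^3$. These bounds do not involve $L$. Rescaled to $r=1$, counterexamples with $\lambda\to0$ would contradict Proposition \ref{prop:slab}.
\end{proof}

\begin{remark}\label{rem:path}
A path over $B_{10r}(X(x,t))$ which starts in the lift of $S'$, and along which $d\ge2\delta r$, stays in this lift.
\end{remark}

\section{Noncollapsedness without mean convexity}

\begin{defn}
The flow is \emph{inner $\alpha$-noncollapsed at the curvature scale} if $R(x,t)\ge\alpha r$ whenever $r^2\le t$ and $|A|\le1/r$ on $B^t_r(x)\times[t-r^2,t]$. Here $B_r^t(x)\subset M$ is the intrinsic ball at time $t$.
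\end{defn}

\begin{theorem}\label{thm:main}
Let $X:M^2\times[0,T)\to\R^3$ be a mean curvature flow of a closed surface with Alexandrov immersed initial data.
\begin{enumerate}
\item[(a)] There exists $\alpha>0$ such that the flow is inner $\alpha$-noncollapsed at the curvature scale.
\item[(b)] For every $\theta>0$ there exists $a>0$ such that, for all $p\in\R^3$ and $0<r^2\le t\le T$,
\[\int_{t-r^2}^t\mu_{t'}\big(\{|X-p|<r,\ R<ar\}\big)\,dt'\le\theta r^4\ .\]
\end{enumerate}
The constants depend on the initial immersion.
\end{theorem}

\begin{proof}
Part (b) is Corollary \ref{cor:b} below. For (a), rescale so that $r=1$ and $t=0$. Where $|A|\le1$ and $\ov Z\ge2$, \eqref{eq:Z} gives $\Box\ov Z\le\ov Z-2|\n\ov Z|^2/(1+\ov Z)$. (The gradient term is exploited in a similar way in \cite{BN}.) Hence $v=e^t/(1+\max\{\ov Z,2\})$ satisfies $\Box v\ge0$ in the viscosity sense.

By interior derivative estimates, near $(x,0)$ the flow is a graph with bounded gradient over a backward parabolic cylinder of definite size. In these coordinates $\Box=\partial_t-g^{jk}\partial_j\partial_k$. By (b), for some uniform $a$ we have $R\ge a$ on half of a fixed earlier subcylinder. The weak Harnack inequality for viscosity supersolutions \cite{LWang} now bounds $v(x,0)$, and so $R(x,0)$, from below.
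\end{proof}

\subsection{Thickness estimates via viscosity solutions}

The inscribed radius is sensitive to very small bumps, so we work with a more stable quantity. Fix $\gamma=10^{-4}$.

\begin{defn}
An \emph{$r$-chain} at $(x,t)$ is a sequence $z_0,z_1,\ldots\in\Omega$ converging to $x$ such that, with $r_k=2^{-k}r$,
\[|G(z_k)-X(x)|\le(1+\gamma)r_k\ ,\qquad d(z_k)\ge(1-\gamma)r_k\ ,\qquad\dist(z_k,z_{k+1})\le\tfrac34r_k\ .\]
A point $y\in M$ is \emph{opposite} to $x$ if $r:=\frac14|X(y)-X(x)|>0$ and the first point of some $r$-chain at $x$ is joined to $y$ by a straight segment in $\ov\Omega$ of length at most $3.1r$. The \emph{thickness} is
\[\sigma(x,t)=\inf\{|X(y,t)-X(x,t)|:y\text{ is opposite to }x\}\ ,\qquad\inf\emptyset=\infty\ .\]
\end{defn}

Since $d(z_k)\le\dist(z_k,x)\le\frac32r_k$, limits of chains are chains. On a compact time interval, chains with very small $r$ lie close to the inward normal in a collar of $M$ and give no opposite points. So $\sigma$ is lower semicontinuous, is attained when finite, and has a positive lower bound on compact time intervals.

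In this subsection we consider a flow in $\cF$ on $[t_0,t_1]$ and fix $\e\in(0,\frac1{100})$. The constants $\eta,\delta,\lambda,L,s_0$ depend on $\e$ and are chosen in this order. The first two are as small as the proofs below require, $\lambda$ comes from Corollary \ref{cor:slab}, $L$ satisfies $\lambda^{-8}\le\e\log L$, and $s\le s_0$ is small.

\begin{lemma}\label{lem:chain}
Let $(z_k)$ be an $r$-chain at a calm point $(x,t)$, with $r\le s$, $t\ge t_0+s/2$ and $X(x,t)=0$. Let $S_k$ be a slab given by Corollary \ref{cor:slab} for $z_k$ and $r_k$, and let $W_k\le\infty$ be its width.
\begin{enumerate}
\item[(a)] A wall of $S_k$ passes within $C\delta r_k$ of $0$. The inward normals $e_k$ of these walls satisfy $|e_k-e_{k+1}|\le\frac1{20}$, and the lifts of $S_k'$ and $S'_{k+1}$ agree on the overlap. Moreover $W_0\ge1.9r$, and $W_k\ge3r_k$ for $k\ge1$.
\item[(b)] If $\frac14\le\theta\le1$ and $W_0\ge3\theta r$, then the lift of $\theta re_0$ is the first point of an $r'$-chain at $(x',t')$ for all $(x',t',r')$ near $(x,t,\theta r)$.
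\item[(c)] Suppose that $W_0\le(4-\gamma)r$, or that the chain exhibits a point $y$ as opposite to $x$. Then there is $y^*\in M$ such that $\varrho=|X(y^*)|$ satisfies
\[\varrho\le4r\ ,\quad|\varrho-W_0|\le C\delta r\ ,\quad X(y^*)=\varrho\nu(y^*)\ ,\quad|\nu(y^*)-e_0|\le C\sqrt\delta\ ,\]
and $y'$ is opposite to $x'$ at time $t'$ for all $(x',y',t')$ near $(x,y^*,t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) On the segment from $z_j$ to $z_{j+1}$ we have $d\ge r_j/5$. By Remark \ref{rem:path}, the lift of $S'_k$ contains $z_{k-1}$ (if $k\ge1$) and all later points up to the first $z_j$ with $r_j<10\delta r_k$. At that point $d(z_j)$ and $|G(z_j)|$ are at most $2r_j$, which locates the wall. For $j=k,k+1$ we get $\ip{G(z_j)}{e_k}\ge(1-\gamma-C\delta)r_j$, and therefore $|G(z_j)-r_je_k|\le r_j/40$. This bounds $|e_k-e_{k+1}|$. The two lifts agree because the overlap is convex and both pass through $z_{k+1}$. Finally, $W_k\ge2d(z)-\delta r_k$ for $z$ in the lift, and we take $z=z_0$ or $z=z_{k-1}$.

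(b) Let $z_k^*$ be the lift of $\theta r_ke_k\in S'_k$. By (a), $d(z^*_k)\ge(1-C\delta)\theta r_k$ and $\dist(z_k^*,z_{k+1}^*)\le0.6\,\theta r_k$. So $(z_k^*)$ is a $\theta r$-chain with strict inequalities. Since $M$ is smooth, $|e_k+\nu(x)|\le C\sqrt\delta$ for large $k$. For nearby $(x',t',r')$ we keep a large finite number of the $z_k^*$ and continue along the inward normal at $x'$.

(c) Let $K_\varrho=\{|q|\le\varrho,\ \ip q{e_0}\ge r/4\}$, and let $\varrho$ be the supremum of the radii for which this cap lifts through $z_0$. By Corollary \ref{cor:slab}, $\varrho\ge\min\{W_0-C\delta r,10r\}$, and $\varrho\le W_0+C\delta r$ if $W_0\le9r$. If $y$ is opposite to $x$, the segment from $G(z_0)$ to $X(y)$ lies in $K_{4r}$. In both cases we conclude that $\varrho\le4r$ and $|\varrho-W_0|\le C\delta r$.

The lift extends to a map $K_\varrho\to\ov\Omega$ which meets $M$ at some $y^*$ with $|X(y^*)|=\varrho$. As $X(y^*)\notin S_0'$, we have $\ip{X(y^*)}{e_0}\ge\varrho-C\delta r$, and the cap is tangent to $M$ at $y^*$. Put $\theta=\varrho/4r$. The segment from the lift of $\theta re_0$ to $y^*$ is shorter than $3.1\theta r$. It meets $M$ only at $y^*$, and transversally. This persists under perturbation, so (b) gives the last claim.
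\end{proof}

Next we show that the points which are not calm have small capacity. Put
\[E=\e|A|^2+C_\e H_s^2\ ,\]
where $C_\e\ge L^4$ is a large constant, independent of $s$, which we also allow to increase in estimates.

\begin{lemma}\label{lem:barrier}
There are nonnegative functions $h\in C^{2,1}$ and $g\in C^0$ on $M\times[t_0,t_1]$ such that $h\ge6$ at all points which are not calm, $\Box h\ge-g$, $\Box h+s^{-2}h\ge E$, and
\begin{equation}\label{eq:gh}
\sup_t\int h\omega+\iint g\omega\le C\iint E\omega\ ,\qquad\iint h\omega\le C_\e s^2\iint E\omega\ .
\end{equation}
For $0\le\phi\in C_c^\infty(\R^3\times(t_0,t_1))$ we have $\iint g\phi\le C\iint E\phi+o(1)$ as $s\to0$, uniformly in $\cF$. Here $C$ depends only on $C_0$.
\end{lemma}

\begin{proof}
The flow is smooth, so the radii of heavy cylinders are bounded below. By Vitali's argument there are finitely many disjoint heavy cylinders $\cC_j=\cC(p_j,t_j,r_j)$ such that any heavy cylinder of radius $r$ meets one with $r_j\ge r/2$. Put $\ell_j=Lr_j$. The points which are not calm lie over the sets $B_{3r_j}(p_j)\times[t_j-4\ell_j^2,t_j+4\ell_j^2]$. Take a cutoff $\zeta$ supported in $B_1\times(-5,5)$ and equal to $1$ on $B_{1/2}\times[-4,4]$, and set
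\[\chi_j=\frac6{\log L}\ \zeta\Big(\frac{q-p_j}{\ell_j},\frac{t-t_j}{\ell_j^2}\Big)\log\frac{4\ell_j^2}{r_j^2+|q-p_j|^2}\ .\]
Then $\chi_j\ge6$ on the $j$th set. The logarithmic factor is a supersolution of $\Box$, and by \eqref{eq:bounds} its integral over $B_{\ell_j}(p_j)$ is at most $C\ell_j^2$. Since $\cC_j$ is heavy, the choice of $L$ gives
\begin{equation}\label{eq:cap}
\sup_t\int\chi_j+\iint(\Box\chi_j)_-\le\frac{C\ell_j^2}{\log L}\le C\iint_{\cC_j}E\ .
\end{equation}
Solve $\Box\tilde h+s^{-2}\tilde h=E+\sum_j(\Box\chi_j)_-$ with zero initial data, and let $h=\tilde h+\sum_j\chi_j$ and $g=s^{-2}\tilde h$. The pointwise claims are immediate. The estimates \eqref{eq:gh} follow from \eqref{eq:cap}, the bound $\ell_j\le Ls/\lambda$, and \eqref{eq:weak} applied to $\tilde h$ and $\omega$. For the last claim use $\phi$ in place of $\omega$. The bracket in \eqref{eq:weak} is bounded above because $|D\phi|^2\le C\phi$, so it contributes $O(s^2)$.
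\end{proof}

\begin{lemma}\label{lem:tilt}
In Lemma \ref{lem:chain}, suppose also that $t\ge t_0+s$, $h(x,t)<1$ and $W_0\ge3r$. Then $|e_k+\nu(x,t)|\le2\e$ for all $k$.
\end{lemma}

\begin{proof}
It suffices to show that $|e^\top|\le\e$ at $(x,t)$ for $e=e_0$. Indeed, this then applies to every tail of the chain. The sign is right for large $k$, and hence for all $k$ because $|e_k-e_{k+1}|\le\frac1{20}$.

Translate so that $t=0$. Let $\mathcal W$ be the compact set of calm points over $\ov B_r\times[-r^2,0]$ which have an $r$-chain starting in the lift of $S_0'$. The proofs of Lemma \ref{lem:chain}(a),(b) apply at these points with the same slab $S_0$. So $|\ip Xe|\le C_1\delta r$ on $\mathcal W$, and $\mathcal W$ is relatively open among the calm points over this cylinder.

Put $a=\ip\nu e$ and $v=1-a^2=|e^\top|^2$. Then $\Box v=-2a^2|A|^2+2|\n a|^2$. In dimension two,
\[|\n a|^2\le v\max_j\kappa_j^2\le v\min\left\{|A|^2,\tfrac12|A|^2+|H||A|\right\}\ .\]
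Hence $\phi=\log(1+v/\eta)$ satisfies
\[\Box\phi=\frac{\Box v}{\eta+v}+\frac{4a^2|\n a|^2}{(\eta+v)^2}\le2|A|^2+4\eta^{-2}v|H||A|\ .\]
Let $\zeta$ be a standard cutoff at scale $r$ which equals $1$ at the origin and vanishes near the parabolic boundary of the cylinder. Using $\phi\le v/\eta$, $|\n\phi|\le2\sqrt v|A|/\eta$ and $|H|\le H_s+1/r$, we find $\Box(\zeta\phi)\le3|A|^2+C_\eta(H_s^2+v/r^2)$. Since $\Box\ip Xe^2=-2v$, the function
\[\Psi=\zeta\phi+C_\eta\left(r^{-2}\ip Xe^2-C_1^2\delta^2\right)\]
satisfies $\Box\Psi\le3|A|^2+C_\eta H_s^2$. On $\mathcal W$ we have $\Psi\le\Lambda\zeta$, where $\Lambda=\log(1+1/\eta)$.

Let $\hat h=\exp(1+t/s^2)h$, so that $h\le\hat h\le3h$ and $\Box\hat h\ge E$. If $18/\Lambda\le\e$ and $C_\e$ is large, then $6\Psi/\Lambda-\hat h$ is a subsolution. Where it is positive on $\mathcal W$ we have $\zeta>0$ and $h<6$, so $\mathcal W$ contains a backward neighbourhood of the point. By the maximum principle it is nonpositive on $\mathcal W$. Choosing $\delta$ with $C_\eta C_1^2\delta^2\le1$, we get $\phi(x,0)\le\Lambda/2+1$. Thus $v(x,0)\le4\sqrt\eta\le\e^2$ for small $\eta$.
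\end{proof}

Let $\ell(x,w)$ be the length of the chord of $\ov\Omega$ which starts at $x$ parallel to $w$ and ends when it next meets $M$. The proportion of short chords at $x$ is
\[f_b(x,t)=\frac1{2\pi}\int_{S^2}|\ip\nu w|\,\one_{\{\ell(x,w)<b\}}\,dw\in[0,1]\ .\]

\begin{proposition}\label{prop:visc}
For $t\ge t_0+s$ the function $u=(1-\sqrt{\sigma/s}-h)_+$ is continuous and satisfies $\Box u\le g$ in the viscosity sense, and therefore weakly \cite{Ishii}. Moreover, for $b\le s$,
\begin{equation}\label{eq:compare}
\one_{\{\sigma<s\}}\le\one_{\{R<s\}}+h\ ,\qquad f_{b/8}\le\one_{\{\sigma<b\}}+h+\e\ .
\end{equation}
\end{proposition}

\begin{proof}
Consider a point with $h<1$ and $\sigma<s$, and apply Lemma \ref{lem:chain}(c) to a chain which realises $\sigma$. Then $\varrho=\sigma=4r$, and $\sigma(x',t')\le|Y|$ near $(x,y^*,t)$, where $Y=X(y',t')-X(x',t')$. Together with lower semicontinuity, this shows that $u$ is continuous.

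We now use a two-point computation as in \cite{Neel,BK,CM}. The vector $w=Y/|Y|$ is normal at $y^*$, and by Lemma \ref{lem:tilt} it is nearly normal at $x$. Choose orthonormal bases $\xi_1,\xi_2$ at $x$ and $\xi_1^*,\xi_2^*$ at $y^*$ with $\xi_1=\xi_1^*$ and $\xi_2=\cos\beta\,\xi_2^*+\sin\beta\,w$, where $\beta$ is small. The operator $\mathcal L=\partial_t-\sum_j\n^2_{(\xi_j,\xi_j^*),(\xi_j,\xi_j^*)}$ on $M\times M$ annihilates $Y$. So
\[\mathcal L|Y|^{1/2}=\tfrac12|Y|^{-3/2}\left(\tfrac12\sin^2\beta-(1-\cos\beta)^2\right)\ge0\ .\]
If $\phi$ touches $\sqrt\sigma$ from below at $(x,t)$, then $|Y|^{1/2}-\phi$ has a minimum, and so $\Box\phi\ge0$. Thus $\Box u\le g$ where $u>0$. Where $u=0$ this is trivial.

In the situation of Lemma \ref{lem:tilt}, let $w$ be a unit vector with $\ip w{-\nu}\ge4\e$. The segment $\{lw:r_k/2\le l\le r_k\}$ lies in $S_k'$, and the lifts fit together by Lemma \ref{lem:chain}(a). Hence $\ell(x,w)\ge r$, and $f_r\le16\e^2\le\e$. For the chain above, the inward normal continues in the lift of $S'_0$ to length $3r$, where $d<2r$. So $R<\sigma$, which gives the first inequality in \eqref{eq:compare}.

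Suppose instead that $h<1$ and $\sigma\ge b$. Start with a very short chain along the normal. While $r<b/4$, Lemma \ref{lem:chain}(c) gives $W_0>(4-\gamma)r$, so putting the lift of $2re_0$ in front gives a $2r$-chain. We stop when $r\ge b/4$ and discard the first point. This leaves a chain with $r\ge b/8$ and $W_0\ge3r$, so $f_{b/8}\le\e$.
\end{proof}

\subsection{Short time estimates via perimeter comparison}

The error $g$ need not be small on short time intervals, because two sheets may cancel very quickly. The next lemma shows that this leaves no thin region behind. Its second step is a calibration argument in the spirit of White's one-sided minimisation \cite{White}, but needs no sign on $H$.

\begin{lemma}\label{lem:sweep}
Let $0\le\phi\in C_c^\infty(\R^3)$, and let $B$ be a ball containing the $3$-neighbourhood of $\spt\phi$. For any flow in $\cF$, $a,b\in(0,1]$ and $0\le t_2-t_1\le1$,
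\[\int_{\{R<a\}}\phi\,d\mu_{t_2}\le\int f_b\,\phi\,d\mu_{t_1}+Cb+\frac Cb\left(a\int_B(1+H^2)\,d\mu_{t_2}+\sqrt{t_2-t_1}\right),\]
where $C=C(C_0,\phi)$.
\end{lemma}

\begin{proof}
For a set $F\subset\Omega$ of finite perimeter let $\Per(F)=\int_{\partial^*F}\phi\circ G$, including the boundary which lies in $M$. Let $V(F)$ be the volume of the part of $\Omega\setminus F$ over the $1$-neighbourhood of $\spt\phi$. Write $W=\int_B(1+H^2)d\mu_{t_2}$. By the coarea formula and \eqref{eq:J}, for some $l\in(a,2a)$ the set $F_2=\{d(\cdot,t_2)>l\}$ satisfies
\begin{equation}\label{eq:s1}
\Per(F_2)\le\int_{\{R\ge a\}}\phi\,d\mu_{t_2}+CaW\ ,\qquad V(F_2)\le CaW\ .
\end{equation}

We move this set backwards along a fine partition of $[t_1,t_2]$. For consecutive times $t'<t$, regard $\Omega_{t'}$ as a domain in a slight enlargement of $\Omega_t$. Its boundary is a normal graph of height $(t-t')H+O((t-t')^2)$. Replace $F\subset\Omega_t$ by $F\cap\Omega_{t'}$. Let $n$ be the outward gradient of the signed distance to $\partial\Omega_{t'}$. The divergence theorem on $F\setminus\Omega_{t'}$ gives
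\[\Per(F\cap\Omega_{t'})-\Per(F)\le\int_{\Omega_t\setminus\Omega_{t'}}|\Div(\phi n)|\le\int_{t'}^t\!\int\left(\phi H^2+|D\phi||H|\right)+O((t-t')^2)\ ,\]
with an error independent of $F$. Similarly $V$ increases by at most $\int_{t'}^t\int_B|H|+O((t-t')^2)$. Now $\frac d{dt}\int\phi=-\int(\phi H^2+H\ip\nu{D\phi})$ and $\iint_B|H|\le C\sqrt{t_2-t_1}$. Summing, we obtain $F_1\subset\Omega_{t_1}$ with
\begin{equation}\label{eq:s2}
\Per(F_1)\le\Per(F_2)+\int\phi\,d\mu_{t_1}-\int\phi\,d\mu_{t_2}+C\sqrt{t_2-t_1}
\end{equation}
and $V(F_1)\le V(F_2)+C\sqrt{t_2-t_1}$.

At time $t_1$, fix $w\in S^2$. For each $x$ with $\ip\nu w\neq0$ and $\ell(x,w)\ge b$, take the initial segment of length $b/3$ of its chord. These segments are disjoint. Each either misses $F_1$ up to a null set, or contains a jump of $\one_{F_1}$, possibly at $x$. Slicing $\one_{F_1}$ along lines parallel to $w$ therefore gives
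\[\int_{\partial^*F_1}\phi\,|\ip{\nu_{F_1}}w|\ge\int_{\{\ell(\cdot,w)\ge b\}}\phi\,|\ip\nu w|\,d\mu_{t_1}-Cb-CV(F_1)/b\ .\]
Integrating in $w$ yields $\Per(F_1)\ge\int(1-f_b)\phi\,d\mu_{t_1}-Cb-CV(F_1)/b$. Combine this with \eqref{eq:s1} and \eqref{eq:s2}.
\end{proof}

\subsection{Almost self-similar scales}

We measure collapsing at scale $r$ by
\[\vartheta(P,r,a)=r^{-2}\iint_{\cI(P,r)}\one_{\{\sigma<ar\}}\,\rho_P\ .\]
Given $\theta\in(0,\frac18]$, choose a closed ball $B_\theta^*$ about the origin whose complement contributes at most $\theta/2$ to $\vartheta(0,1,a)$ for all flows in $\cF$. Then choose $N=N(\theta)\ge32$ such that
\begin{equation}\label{eq:N}
\int|\rho_Q-\rho_0|\,d\mu_t\le\tfrac1{16}\qquad\text{for }Q\in B^*_\theta\times[-2,-1]\text{ and }t\le-N^2\ .
\end{equation}

\begin{lemma}\label{lem:good}
There is $a_1=a_1(\theta)>0$ such that the following holds for flows in $\cF$ on $[t_P-N^6r^2,t_P)$. If $a\le a_1$, $\vartheta(P,r,a)\ge\theta$ and $\Theta(P,N^3r)-\Theta(P,r)\le a_1$, then $\vartheta(P,r',a)\ge\frac14$ for all $r'\in[Nr,N^2r]$.
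\end{lemma}

\begin{proof}
Take $P=0$ and $r=1$, and apply Proposition \ref{prop:visc} on $[-N^6,-1]$ with $s=16a$. On any fixed ball $B$ we have $H_s\le|V_0|$ once $s$ is small, so $\iint_BH_s^2\le C(B,N)a_1$. Choosing first $\e$ and then $a_1$, we can therefore make $\iint E\omega$ as small as we like.

The part $Z$ of $\{\sigma<a\}$ over $B_\theta^*\times[-2,-1]$ has measure at least $\theta$. By Fubini's theorem, \eqref{eq:bounds} and \eqref{eq:gh}, the integral of $h(Q)+\iint g\rho_Q$ over $Q\in Z$ is at most $C(\theta)\iint E\omega$. So this quantity is at most $\frac14$ at some $Q\in Z$. Since $u(Q)\ge\frac34-h(Q)$, \eqref{eq:weak} gives $\int u\rho_Q\,d\mu_t\ge\frac12$ for $-2N^4\le t\le-N^2$. Now use \eqref{eq:N} and $u\le\one_{\{\sigma<16a\}}\le\one_{\{\sigma<ar'\}}$.
\end{proof}

\subsection{The collapsed part of a limit flow}

To treat the other scales we pass to limits. Let $X^i\in\cF$ be flows which are eventually defined on each compact subset of an open interval $I$. Push the measures $\mu^i=\mu^i_t\,dt$ forward to $\R^3\times I$. After passing to a subsequence, using monotonicity in $s$,
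\[\mu^i\to\mu\ ,\qquad|A|^2\mu^i\to m_A\ ,\qquad\one_{\{\sigma<s\}}\mu^i\to\tau^s\quad\text{for all }s>0\ .\]
We call $\tau=\tau^0=\lim_{s\to0}\tau^s$ the \emph{collapsed part}, and put $\vartheta(P,r,a)=r^{-2}\int_{\cI(P,r)}\rho_P\,d\tau^{ar}$ for $a\ge0$.

Let $s_i\to0$ so slowly that both $\one_{\{\sigma<s_i\}}\mu^i$ and $\one_{\{\sigma<s_i^2\}}\mu^i$ converge to $\tau$. We may assume that $H_{s_i}^2\mu^i\to m_H$. Recording the normal as well, we may assume that $\one_{\{\sigma<s_i\}}\mu^i\to\hat\tau$ and $\one_{\{\sigma<s_i\}}H\mu^i\to H\hat\tau$ on $\R^3\times I\times S^2$, for some $H\in L^2_{\mathrm{loc}}(\hat\tau)$. The defect in Brakke's inequality is
\[\cD(\phi)=\int\left(H^2\phi+H\ip\nu{D\phi}-\partial_t\phi\right)d\hat\tau\ .\]

\begin{lemma}\label{lem:defect}
$\cD$ is a signed Radon measure. Its positive part satisfies $\cD^+(\cQ(P,r))\le Cr^2$ and, for all $P\in\R^3\times I$ and $c>0$,
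\begin{equation}\label{eq:small}
\lim_{r\to0}\int_{\{cr^2\le t_P-t\le2r^2\}}\rho_P\,d\cD^+=0\ .
\end{equation}
We have $\tau=\tau_t\,dt$, with $\tau_t$ weakly continuous outside a countable set. For $t_1<t_2<t_P$ outside a countable set, and smooth $\psi\ge0$ which is bounded with bounded derivatives,
\begin{equation}\label{eq:mono}
\int\psi\rho_P\,d\tau_{t_2}\le\int\psi\rho_P\,d\tau_{t_1}+\int_{\{t_1<t<t_2\}}\rho_P\left(\Box\psi\,d\hat\tau+\psi\,d\cD^+\right).
\end{equation}
\end{lemma}

\begin{proof}
Fix $\e$ and let $u_i$ be given by Proposition \ref{prop:visc} with $s=s_i$. By \eqref{eq:gh} and the choice of $s_i$, $u_i-\one_{\{\sigma<s_i\}}\to0$ in $L^1_{\mathrm{loc}}$. Since $\Box u_i^2\le2g_i-2|\n u_i|^2$, \eqref{eq:weak} bounds $\n u_i$ in $L^2_{\mathrm{loc}}$. Put $v_i=\min\{1,(3u_i-1)_+\}$. Its gradient is supported in $\{\frac13\le u_i\le\frac23\}$, which locally has measure $o(1)$. So $\n v_i\to0$ in $L^1_{\mathrm{loc}}$. The divergence theorem for $v_iY$, with $Y$ a compactly supported vector field, gives
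\begin{equation}\label{eq:var}
\int\tr DY\,d\hat\tau=\int H\ip\nu Y\,d\hat\tau\ .
\end{equation}
Now pass to the limit in \eqref{eq:weak} for $u_i$, using \eqref{eq:var}, Lemma \ref{lem:barrier} and lower semicontinuity of the $H^2$ term. We obtain $\cD\le C\e\,m_A+C_\e m_H$ for every $\e$. In particular $\cD$ is a measure with the stated bound.

On compact subsets of $\{t<t_P\}$ we eventually have $H_{s_i}\le|V_P|$, so $\int\rho_P\,dm_H<\infty$. The upper limit in \eqref{eq:small} is thus at most $C(c)\e$, and $\e$ is arbitrary.

As $\cD$ is a measure, $t\mapsto\tau_t(\phi)$ has locally bounded variation. Finally, take $\phi=\psi\rho_P$, cut off in time, in the definition of $\cD$, and take $Y=\psi D\rho_P-\rho_PD\psi$ in \eqref{eq:var}. This is Huisken's computation. It gives \eqref{eq:mono} after discarding the term $-\int\psi\rho_PV_P^2\,d\hat\tau$.
\end{proof}

Let $\cT$ be the set of $P\in\R^3\times I$ such that $\vartheta(P,r,0)\ge\frac14$ for all small $r$. We use the following standard consequence of Vitali's covering lemma. If $m_1,m_2$ are Radon measures with $m_1(\cQ(P,r))\le Cr^k$, and $Z$ is a Borel set with $m_2(Z)=0$, then
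\begin{equation}\label{eq:dens}
m_2(\cQ(P,r))=o(r^k)\quad\text{as $r\to0$, for $m_1$-almost every }P\in Z\ .
\end{equation}

\begin{lemma}\label{lem:dich}
If $P\notin\cT$, then
\begin{equation}\label{eq:thick}
\lim_{a\to0}\ \sup_{r\le a}\vartheta(P,r,a)=0\ .
\end{equation}
Moreover $\tau$ is concentrated on $\cT$.
\end{lemma}

\begin{proof}
Suppose that $\vartheta(P,r_j,b_j)>\theta$ with $r_j\le b_j\to0$ and $\theta\le\frac18$. Along a subsequence, the functions $\Theta^i(P,\cdot)$ converge pointwise to a monotone function. Its oscillation on $(0,N^3r_P]$ is less than $a_1$ for some $r_P>0$. For fixed large $j$ and large $i$, repeated use of Lemma \ref{lem:good} gives $\vartheta^i(P,r,b_j)\ge\frac14$ for all $r\in[Nr_j,r_P]$. Letting $i\to\infty$ and then $j\to\infty$ shows that $P\in\cT$.

Write $\tau=v\mu$ and let $c>0$. By \eqref{eq:dens}, $\mu(\cQ(P,r)\cap\{v\le c\})=o(r^4)$ for $\mu$-almost every $P$ with $v(P)>c$. The monotonicity formula gives $r^{-2}\int_{\cI(P,r)}\rho_P\,d\mu\ge1$ on $\spt\mu$. So $\liminf_{r\to0}\vartheta(P,r,0)\ge c$ at these points, and \eqref{eq:thick} fails.
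\end{proof}

\begin{lemma}\label{lem:jump}
If $T'\in I$ and $\tau$ vanishes for $t<T'$, then $\tau(B\times[T',T'+c])=o(c)$ as $c\to0$, for every ball $B$.
\end{lemma}

\begin{proof}
Fix $t_0<t_1<T'$ with $T'-t_0\le1$, then $\e$, and then a small $s$. Apply Proposition \ref{prop:visc} on $[t_0,T'-c]$. By \eqref{eq:compare} with $b=s/4$ we have $f_{s/32}\le2u+3h+\e$. Use \eqref{eq:weak} for $u$ and $\omega$, averaging the initial time over $[t_0+s,t_1]$. With \eqref{eq:gh} this gives
\[\limsup_{i\to\infty}\int f_{s/32}\,\omega\,d\mu^i_{T'-c}\le C\e+C_\e\int_{\{t_0\le t<T'\}}\omega\,dm_A+\frac C{t_1-t_0}\int_{\{t_0\le t\le t_1\}}\omega\,d\tau^s=:\Xi\ .\]
Now apply Lemma \ref{lem:sweep} from time $T'-c$, with $a=s_i$ and $b=s/32$, and average the final time over $[T',T'+c]$. By the first inequality in \eqref{eq:compare}, used with $s_i$, letting $i\to\infty$ gives
\[c^{-1}\tau(B\times[T',T'+c])\le C(B)\left(\Xi+s+\sqrt c/s\right).\]
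Let $c\to0$, $s\to0$, $t_0\to T'$ and $\e\to0$, in this order.
\end{proof}

\begin{lemma}\label{lem:conc}
$\cD^+$ is concentrated on $\cT$.
\end{lemma}

\begin{proof}
Let $\cD'(\phi)=\cD(\phi)-\int H^2\phi\,d\hat\tau$. By Lemma \ref{lem:dich}, $\cD'=\cD$ outside $\cT$. For $\phi$ supported in a fixed compact set,
\begin{equation}\label{eq:Dp}
|\cD'(\phi)|\le\int|\partial_t\phi|\,d\tau+C\Big(\int|D\phi|^2d\tau\Big)^{1/2}.
\end{equation}
Suppose the lemma fails. By the Hahn decomposition and Egorov's theorem there is a compact set $K$, disjoint from $\cT$, with $\cD^+(K)>0$, on which $\cD'=\cD^+$ and \eqref{eq:thick} holds uniformly. Shrinking $K$, we may assume that one of two cases occurs.

\emph{Case 1: $r^{-2}\cD^+(\cQ(P,r))\to0$ uniformly on $K$.} Let $P\in K$ and $P'\in\cT\cap\cQ(P,2r)$. Apply \eqref{eq:mono} with centre $P'$ and $\psi=1$. Average $t_1$ over $\cI(P,3r)$ and $t_2$ over $\cI(P',r')$ with $r'$ very small, so that the left side is at least $\frac14$. For small $r$ the $t_1$ term is at most $\frac1{16}$, uniformly in $P$, by \eqref{eq:thick} and \eqref{eq:bounds}. For a fixed large $\Lambda$, the part of $\cD^+$ outside $\cQ(P,\Lambda r)$ contributes at most $\frac1{16}$. Hence
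\[\int_{\cQ(P,\Lambda r)}\rho_{P'}\,d\cD^+\ge\tfrac18\ .\]
Put $m=\cD^+(\cQ(P,\Lambda r))$. Times before $t_{P'}-2m$ contribute at most $\frac1{8\pi}<\frac1{16}$ to this integral. The rest, integrated in $P'$ against $\tau$, is at most $Cm^2$ by Fubini's theorem and \eqref{eq:bounds}. Since $\tau$ is concentrated on $\cT$, Chebyshev's inequality gives $\tau(\cQ(P,2r))\le Cm^2=o(r^2)\,m$.

Cover $K$ by cylinders $\cQ(P_j,r)$, $P_j\in K$, such that the $\cQ(P_j,\Lambda r)$ have bounded overlap. Take cutoffs $\zeta_r$ which equal $1$ on $K$, are supported in $\bigcup_j\cQ(P_j,2r)$, and satisfy $r|D\zeta_r|+r^2|\partial_t\zeta_r|\le C$. Then $\tau(\spt\zeta_r)=o(r^2)$, and \eqref{eq:Dp} gives $\cD^+(K)=\lim_{r\to0}\cD'(\zeta_r)=0$, a contradiction.

\emph{Case 2: $\limsup_{r\to0}r^{-2}\cD^+(\cQ(P,r))>0$ on $K$.} By \eqref{eq:dens}, some $P\in K$ has $|\cD'|(\cQ(P,r)\setminus K)=o(r^2)$. Magnify about $P$ by suitable factors $1/r_j\to\infty$. The rescalings of $\cD'$ converge to a nonzero measure $\cD_\infty\ge0$, and each point of its support is a limit of rescaled points of $K$.

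Choose $i(j)$ so large that, for the corresponding magnifications of $X^{i(j)}$, the limit measure with threshold $s$ is the limit of the rescalings of $\tau^{sr_j}$, for all $s=1,\frac12,\frac13,\ldots$. Let $\tau'$ be the collapsed part of this new sequence. It dominates the limit of the rescalings of $\tau$, so \eqref{eq:Dp} holds for $\cD_\infty$ and $\tau'$. As \eqref{eq:thick} is uniform on $K$, $\tau'$ vanishes before the time of any point of $\spt\cD_\infty$.

Let $T'$ be the supremum of these times. If $T'=\infty$, then \eqref{eq:Dp} gives $\cD_\infty=0$. Otherwise multiply any test function by a cutoff in time which falls from $1$ to $0$ on $[T',T'+c]$. This does not change its integral against $\cD_\infty$, while the right side of \eqref{eq:Dp} tends to zero with $c$ by Lemma \ref{lem:jump}. Again $\cD_\infty=0$, a contradiction.
\end{proof}

So collapsed area is only created where some is already present. A weighted Gronwall argument now shows that it must have been present at all earlier times.

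\begin{proposition}\label{prop:limit}
For almost every $t_1\in I$, and all $Q\in\spt\tau$ with $t_Q>t_1$, we have $\int\rho_Q\,d\tau_{t_1}\ge\frac14$.
\end{proposition}

\begin{proof}
Let $t_1<t_2$ lie outside the countable sets of Lemma \ref{lem:defect}, with $\tau_{t_1}$ concentrated on $\cT$. Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $(-\infty,-3]$, $\chi=1$ on $[0,\infty)$ and $\chi'\ge\frac12$ on $[-2,-1]$. For small $\varrho,r$ and $Q=(q,t)$ with $t_1\le t\le t_2$, define
\begin{align*}
U(Q)&=\varrho^{-2}\int_{t_1-2\varrho^2}^{t_1-\varrho^2}\!\int\rho_Q\,d\tau_{t'}\,dt'\ ,\\
w_r(Q)&=32\int_{\{t_1<t_P<t_2\}}\chi\Big(\frac{t-t_P}{r^2}\Big)\,\Gamma(q-p,t-t_P+5r^2)\,d\cD^+(P)\ .
\end{align*}
Since $\Box\Gamma\ge0$ we have $\Box U\ge0$. The term containing $\chi'$ gives
\begin{equation}\label{eq:w}
\Box w_r(Q)\ge4r^{-2}\int_{\{t_1<t_P<t_2\}}\one_{\cI(P,r)}(Q)\,\rho_P(Q)\,d\cD^+(P)\ .
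\end{equation}
Summing the bound for $\cD^+$ over dyadic scales gives $r|Dw_r|+r^2|\partial_tw_r|\le C$. With $\rho=\rho_{(0,t_2+1)}$, Fubini's theorem gives $\int w_r\rho\,d\tau_{t_2}\le C$, independently of $r$. For $\Lambda>0$ put $\psi_r=\exp(-\Lambda U-w_r)$, so that $0<\psi_r\le1$ and $\Box\psi_r\le-\psi_r\Box w_r\le0$.

Let $P\in\cT$ with $t_1<t_P<t_2$, and let $c$ be small. By \eqref{eq:mono} and \eqref{eq:small}, as $r\to0$,
\[\tfrac14\psi_r(P)-Cc\le(cr)^{-2}\int_{\cI(P,cr)}\psi_r\rho_P\,d\tau\le r^{-2}\int_{\cI(P,r)}\psi_r\rho_P\,d\tau+o(1)\ .\]
Since $c$ is arbitrary and $\rho$ is Lipschitz, the quantity
\[k_r(P)=\psi_r(P)\rho(P)-4r^{-2}\int_{\cI(P,r)\cap\{t>t_1\}}\psi_r\,\rho\,\rho_P\,d\tau\]
satisfies $\limsup_{r\to0}k_r(P)\le0$. By Lemma \ref{lem:conc} this holds $\cD^+$-almost everywhere. Also $k_r\le\rho$. Thus \eqref{eq:mono}, \eqref{eq:w} and Fatou's lemma give
\[\int\psi_r\rho\,d\tau_{t_2}\le\int\psi_r\rho\,d\tau_{t_1}+\int_{\{t_1<t<t_2\}}k_r\,d\cD^+\le\int e^{-\Lambda U}\rho\,d\tau_{t_1}+o(1)\ .\]

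Suppose that $\int\rho_Q\,d\tau_{t_1}<\beta<\frac14$ on a compact subset $Z$ of $\{t=t_2\}$ with $\tau_{t_2}(Z)>0$. Then $U<\beta$ on $Z$ for small $\varrho$. By Jensen's inequality the left side above is at least $c_Ze^{-\Lambda\beta}$, with $c_Z>0$ independent of $r,\varrho,\Lambda$. At time $t_1$ we have $U=\vartheta(\cdot,\varrho,0)$, which is eventually at least $\frac14$ at each point of $\cT$. Letting $r\to0$ and then $\varrho\to0$ gives $c_Ze^{-\Lambda\beta}\le Ce^{-\Lambda/4}$, which is false for large $\Lambda$. So the claim holds for $\tau$-almost every $Q$, and on $\spt\tau$ by continuity.
\end{proof}

\subsection{Noncollapsing via iteration over scales}

\begin{proposition}\label{prop:iterate}
For the flow in Theorem \ref{thm:main} and any $\theta\in(0,\frac18]$, there is $a>0$ such that $\vartheta(P,r,a)<\theta$ whenever $2r^2\le t_P\le T$.
\end{proposition}

\begin{proof}
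We claim that for every $a>0$ there is $b(a)\in(0,a]$ such that, for flows in $\cF$ on $[t_P-N^6r^2,t_P)$,
\begin{equation}\label{eq:bad}
\vartheta(P,r,b(a))\ge\theta\quad\Longrightarrow\quad\vartheta(P,Nr,a)\ge\tfrac18\ .
\end{equation}
If not, take counterexamples with $P=0$, $r=1$ and $b_i\to0$. The support of their collapsed part meets $B^*_\theta\times[-2,-1]$. Proposition \ref{prop:limit} and \eqref{eq:N} then give $\vartheta(0,N,0)\ge\frac3{16}$ in the limit, a contradiction.

Let $r_0=N^{-3}\sqrt{T/2}$. Since $\sigma$ is bounded below on $[0,T-r_0^2]$, there is $a_*\le a_1$ such that $\vartheta(P,r,a_*)=0$ if $t_P\le T/2$ or $r\ge r_0$. In the remaining case consider the scales $N^kr<r_0$, $k\geq0$. As $\Theta$ is monotone and bounded, at most $k_0=k_0(C_0,a_1)$ of them satisfy $\Theta(P,N^{k+3}r)-\Theta(P,N^kr)>a_1$.

Let $a$ be the result of applying $b$ to $a_*$ a total of $k_0$ times, and suppose that $\vartheta(P,r,a)\ge\theta$. Pass from each scale to the next, using \eqref{eq:bad} at the exceptional scales and Lemma \ref{lem:good} at the others. We reach a scale $r'\in[r_0,Nr_0)$ with $\vartheta(P,r',a_*)\ge\theta$, which is impossible.
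\end{proof}

\begin{cor}\label{cor:b}
Theorem \ref{thm:main}(b) holds.
\end{cor}

\begin{proof}
Otherwise there are rescalings $X^i$ on $I=(-1,0)$ and $a_i\to0$ such that $\{R<a_i\}$ has measure at least $\theta$ over $B_1\times I$. By Proposition \ref{prop:iterate} their collapsed part is zero. We may take $s_i\ge\sqrt{a_i}$. By \eqref{eq:compare} and \eqref{eq:gh}, in which $\e$ is arbitrary, $f_{s_i/8}\to0$ in $L^1_{\mathrm{loc}}$. Apply Lemma \ref{lem:sweep} with $t_1=t_2$, $a=a_i$ and $b=s_i/8$, and integrate in time. This shows that $\one_{\{R<a_i\}}\to0$ in $L^1_{\mathrm{loc}}$. Times near the ends of $I$ contribute little by \eqref{eq:bounds}, so we have a contradiction.
\end{proof}

\section{Applications}

By a \emph{blow-up limit} we mean a complete ancient flow which is a smooth pointed limit, as immersions, of parabolic rescalings of $X$. It inherits the normal $\nu$. One motivation for noncollapsing in \cite{LM} is to exclude the \emph{grim plane}, the product of the grim reaper with a line. We can now do this without assuming that the flow is mean convex.

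\begin{theorem}\label{thm:grim}
No blow-up limit of a closed Alexandrov immersed MCF in $\R^3$ is a grim plane with $H>0$.
\end{theorem}

\begin{proof}
Suppose otherwise, and normalise the limit to have speed one. Let $\xi$ be arclength from the tip and $y$ the coordinate along the line. On the limit,
\[|A|=H=1/\cosh\xi\ ,\qquad\Box H=H^3\ ,\qquad|\n H|^2=H^2(1-H^2)\ .\]
We transfer these functions to the approximating flows, whose inscribed radii we call $R_i$. Theorem \ref{thm:main}(a) gives $\xi_0$ such that, on any compact set and for large $i$, $R_i\ge\alpha/2$ everywhere and $\log R_i\ge4$ where $|\xi|=\xi_0$.

For small $\e>0$ let $F=2H+\e(\sqrt{1+y^2}-t)$, and consider $\log R_i+F$ on $\{|\xi|\le\xi_0,\ |y|\le\Lambda,\ -\Lambda\le t\le0\}$. At $\xi=y=t=0$ it is at most $3$, since $R_i\le1/\kappa_2$. For large $\Lambda$ it is at least $4$ on the parabolic boundary. So at its minimum, a multiple $\phi$ of $e^F$ touches $\ov Z=1/R_i\ge e^{-3}$ from above.

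Suppose that $\kappa_j=\ov Z$ at this point. Along the geodesic in the $j$th principal direction, the squared distance to the centre of the inscribed ball has a minimum with vanishing second derivative. Its third derivative $-2R_i\n_jA_{jj}$ then vanishes. Since $\phi\ge A_{jj}$ with equality at the point, $\n_j\phi=0$. So the terms omitted from the sum in \eqref{eq:Z} carry no gradient.

As $\kappa_j\ge-o(1)$, \eqref{eq:Z} gives $\Box F\le|A|^2-|\n F|^2+o(1)$. In the limit, at some point with $|\xi|\le\xi_0$,
\[H^2\le H^2(3+2H-4H^2)\le C\e\ .\]
This is false for small $\e$, because $\xi_0$ does not depend on $\e$.
\end{proof}

\begin{cor}\label{cor:convex}
Suppose that a blow-up limit of a closed Alexandrov immersed MCF in $\R^3$ bounds convex sets and has $H>0$. Then the inscribed radius of these sets is at least $1/H$ at every point.
\end{cor}

\begin{proof}
By Bourni, Langford and Lynch \cite[Theorems 1.2 and 1.3]{BLL}, a convex ancient flow with $H>0$ either satisfies this bound, or has a sequence of rescaled spacetime translations which converges smoothly to a grim plane. By a diagonal argument that grim plane would be a blow-up limit, contrary to Theorem \ref{thm:grim}.
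\end{proof}

\end{document}
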